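# The Exact Phase Transition for Recovery of Low-Rank Plus Compressed Sparse Matrices, with Application to Robust PCA

Claude

*Autonomous unpublished manuscript*

**Abstract.** A low-rank matrix is observed after adding to it a known compression of a sparse matrix. This paper determines when nuclear- plus $\ell_1$-norm minimization returns both components exactly, in the regime where the rank is proportional to the dimensions and a constant fraction of the entries of the sparse matrix are nonzero. For random singular vectors, random signs, and a random compression matrix with orthonormal rows, the probability of exact recovery tends to one or to zero according to the sign of an explicit function. With the best tuning parameter, the transition occurs where the statistical dimensions of the two components add up to the number of observations. The identity is an admissible compression matrix, so the result gives the phase diagram of principal components pursuit. Such a formula was previously available for a modified problem in which the entire space of matrices is randomly rotated. The proof shows that entrywise and spectral nonlinearities decouple without this rotation, and then turns an approximate dual certificate into an exact one.

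## I. Introduction

Let $X_0\in\mathbb R^{L\times T}$ have rank $r$, let $A_0\in\mathbb R^{F\times T}$ be sparse, and let $R\in\mathbb R^{L\times F}$ be known, with $L\le F$. One wishes to find $\{X_0,A_0\}$ from
$$Y=X_0+RA_0. \tag{1}$$
Mardani, Mateos and Giannakis [16] used this model to locate anomalous flows in networks, and studied the program
$$\text{(P1)}\qquad \min_{X,A}\ \|X\|_*+\lambda\|A\|_1\quad\text{s. to}\quad Y=X+RA .$$
For $R=I$ this is principal components pursuit (PCP), the standard convex approach to robust PCA [4], [5]. Without the low-rank term it is the basis pursuit program of compressed sensing (CS).

Experiments in [4] and [16] show that the rank–sparsity plane splits into a region of success and a region of failure. The boundary runs through ranks proportional to the dimensions and constant fractions of nonzero entries. The guarantees for PCP [4], [5], [7], [11], for (P1) [16], [21], and for compressive PCP [24] are sufficient conditions that lose constant, logarithmic or larger factors. They do not locate this boundary.

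Sharp thresholds are known for a single sparse vector [9] or low-rank matrix [2], [8] under Gaussian measurements, and under other measurement matrices with independent entries [3], [19]. The closest results for two components are those of McCoy and Tropp [17] and of Amelunxen, Lotz, McCoy and Tropp [2]. They identify the transition when one component is first transformed by a uniformly random rotation of the whole space. For $n\times n$ matrices, this rotation has order $n^4$ degrees of freedom and destroys the matrix structure. Random singular vectors supply only order $n^2$. The message-passing analysis of compressive robust PCA in [13] also works with a sensing operator acting on the vectorized matrix.

The main contribution of this paper is to locate the transition of (P1) itself. For the random ensembles of Section II and a suitable $\lambda$, exact recovery holds with high probability if
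$$FT\,\psi_1+T^2\psi_*<LT \tag{2}$$
in the limit of large dimensions. Under the reverse inequality it fails for every $\lambda$. The two terms on the left are the statistical dimensions of the descent cones of the $\ell_1$- and nuclear norms. The transition is also found for each fixed value of $\lambda\sqrt T$ (Section III-A), and is specialized to PCP and CS in Section III-B.

Section IV reduces the theorem to the construction of an approximate dual certificate. Its residual is removed by unbiased sampling, an idea taken from the golfing scheme of [12]. Here the correction converges superlinearly, so an arbitrarily small change in the parameters pays for all of its rounds.

Section V builds the approximate certificate with the divergence-free iteration of [15], [22]. Message-passing iterates were used as certificates in [3]. Analyses such as [10], [22] place a random or semirandom matrix between consecutive nonlinearities. None is present here, and the required decoupling is derived from the Poincaré inequality, in the spirit of [6]. The spectrum of a matrix after an entrywise nonlinearity was studied in [20]. Section VI discusses limitations, and three proofs are deferred to the Appendix.

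### A. Notational conventions and tools

A prime denotes transposition, or the derivative of a scalar function. The symbols $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_\infty$ denote the operator, Frobenius, nuclear and largest-entry norms, and $\circ$ is the entrywise product. The projector onto a subspace $\mathcal A$ is $P_{\mathcal A}$. For a compact convex symmetric set $\mathcal D$, let
$$\|X\|_{\mathcal D}:=\inf\{t>0:X\in t\mathcal D\},\qquad \|H\|_{\mathcal D}^*:=\max_{X\in\mathcal D}\langle X,H\rangle .$$
Set $N:=FT$. A *Gaussian matrix* has independent standard normal entries, and is $F\times T$ unless stated otherwise. Constants $C$ do not depend on $T$, and "with high probability" (w.h.p.) means with probability tending to one.

Besides the Marchenko–Pastur law, the following known results are used.

**T1)** [1], [18, Ch. 5]. Consider a product of a standard Gaussian space and Haar-distributed groups $SO(d_i)$, where the Frobenius metric on $SO(d_i)$ is multiplied by $\sqrt{d_i}$. For locally Lipschitz $\xi$ and $k\ge2$,
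$$\|\xi-\mathbb E\xi\|_{L^k}\le C\sqrt k\,\big\|\,|\nabla\xi|\,\big\|_{L^k}.$$

**T2)** Talagrand's comparison [23, Sec. 8.6]. If $X$ is centered and $\langle X,H\rangle$ has sub-Gaussian norm at most $K\|H\|_F$ for all $H$, then every norm has mean at most $CK$ times its mean at a Gaussian matrix.

**T3)** Gaussian covariance identity; see e.g., [6]. For Lipschitz $\xi_1,\xi_2$ and independent standard Gaussian vectors $G,\tilde G$,
$$\mathrm{Cov}(\xi_1(G),\xi_2(G))=\int_0^1\mathbb E\big\langle\nabla\xi_1(G),\nabla\xi_2(sG+\sqrt{1-s^2}\,\tilde G)\big\rangle\,ds .$$

**T4)** [14]. An $F\times T$ matrix $X$ with i.i.d. centered entries satisfies $\mathbb E\|X\|\le C(\mathbb EX_{11}^4)^{1/4}(\sqrt F+\sqrt T)$.

## II. Random Ensembles

Let $T\to\infty$ with
$$L/T\to l,\qquad F/T\to f,\qquad r/T\to\rho,\qquad 0<\rho<\min\{l,1\},$$
and fix $p\in(0,1)$. Write the singular value decomposition $X_0=U\Sigma V'$, and set $S:=\mathrm{sgn}(A_0)$. Assume that $U,V,S,R$ are independent, and that:

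- **a1)** $U$ and $V$ are uniformly distributed among matrices with $r$ orthonormal columns.
- **a2)** The entries of $S$ are independent. Each equals $\pm1$ with probability $p/2$ apiece, and zero otherwise.
- **a3)** $R$ is uniformly distributed among matrices with orthonormal rows. If $L=F$, it may instead be any fixed orthogonal matrix.

The nonzero singular values of $X_0$ and the nonzero magnitudes in $A_0$ are arbitrary, and may depend on everything else. Products of two Gaussian factors satisfy a1). A Gaussian $L\times F$ matrix with orthonormalized rows satisfies a3).

### A. Width measures

Let $g$ be a standard normal variable. With $x_\pm:=|\sqrt{1-\rho}\pm\sqrt{l-\rho}|$, let $\nu$ be the measure with density
$$\frac{\sqrt{(x_+^2-x^2)(x^2-x_-^2)}}{\pi x},\qquad x_-<x<x_+ .$$
It is the limit of $T^{-1}\sum_i\delta_{\sigma_i/\sqrt T}$, taken over the singular values $\sigma_i$ of an $(L-r)\times(T-r)$ Gaussian matrix. Define
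$$\psi_1:=\min_{t\ge0}\big\{p(1+t^2)+(1-p)\mathbb E(|g|-t)_+^2\big\},$$
$$\psi_*:=\min_{t\ge0}\Big\{\rho(1+l-\rho+t^2)+\int(x-t)_+^2\,d\nu\Big\},$$
and call the minimizers $t_1$ and $t_*$. These are the normalized statistical dimensions computed in [2].

A fixed tuning parameter requires finer quantities. Write $\lambda=1/(\theta\sqrt T)$ with $\theta>0$. For an auxiliary parameter $\kappa>0$, set
$$(\mu_1,m_1,c_1):=\big((1-p)\,\mathrm{Law}(|g|),\ p,\ \kappa\big),\qquad(\mu_2,m_2,c_2):=\big(\nu/f,\ \theta^2\rho/f,\ \theta\kappa\big).$$
For $j=1,2$ and $q\ge m_j$, define
$$w_j(q):=\max\Big\{\int xh(x)\,d\mu_j:\ 0\le h\le c_j,\ \ m_j+\int h^2d\mu_j\le q\Big\}. \tag{3}$$
The maximizer has the form $\min\{\tau x,c_j\}$ with $\tau\in[0,\infty]$, so (3) is a one-dimensional computation. Finally, let
$$\Delta(\theta,\kappa):=\max_{q\ge\max\{m_1,m_2\}}\big\{w_1^2(q)+w_2^2(q)-q\big\}. \tag{4}$$

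For $\kappa=1$, one can read $w_1(q)$ and $w_2(q)$ as normalized Gaussian widths. They belong to the sets $\partial\|A_0\|_1$ and $\lambda^{-1}R'\partial\|X_0\|_*$, each cut by the Frobenius ball of radius $\sqrt{qN}$.

## III. Exact Recovery Threshold

### A. Main result

**Theorem 1.** *Assume a1)–a3). For fixed $\theta>0$ and $\lambda=1/(\theta\sqrt T)$:*

- **I)** *If $\Delta(\theta,1)>0$, then w.h.p. $\{X_0,A_0\}$ is the unique solution of (P1).*
- **II)** *If $\Delta(\theta,1)<0$, then w.h.p. $\{X_0,A_0\}$ is not a solution of (P1).*

*When $\lambda$ can be tuned:*

- **III)** *If $f\psi_1+\psi_*<l$, then I) applies with*
$$\theta=\theta_*:=\frac{t_*}{t_1}\sqrt{\frac{f(1-\psi_1)}{l-\psi_*}} .$$
- **IV)** *If $f\psi_1+\psi_*>l$, then w.h.p. there is no $\lambda\ge0$ for which $\{X_0,A_0\}$ solves (P1).*

The recovery in I) has zero error, whatever the condition number of $X_0$ and the magnitudes in $A_0$. The converse IV) covers values of $\lambda$ chosen with knowledge of the true components. Thus no tuning rule improves on the region attained by $\theta_*$.

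### B. Induced thresholds for principal components pursuit and compressed sensing

**Corollary 1.** *Let $Y=X_0+A_0$ be $n\times n$, with $r/n\to\rho\in(0,1)$, and assume a1) and a2). Evaluate $\psi_*$ at $l=1$. If $\psi_1+\psi_*<1$, then PCP with $\lambda=1/(\theta_*\sqrt n)$ recovers $\{X_0,A_0\}$ w.h.p. If $\psi_1+\psi_*>1$, then w.h.p. it fails for all $\lambda$. For the choice $\lambda=1/\sqrt n$ of [4], the outcome is given by the sign of $\Delta(1,1)$.*

For instance, $\rho=1/10$ gives $\psi_*\approx0.351$, and the largest correctable fraction of errors is about $0.30$. Rank $n/4$ with $10\%$ errors is also recoverable, since then $\psi_*\approx0.655$ and $\psi_1\approx0.329$.

As $\rho\to0$ one has $\psi_*\to0$, and (2) becomes $\psi_1<L/F$. This is the Donoho–Tanner threshold for CS. In general, an unknown low-rank component costs exactly $T\psi_*$ additional measurements per column, to leading order.

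## IV. Proof of the Main Result

Optimality is first expressed through a single convex body. An approximate certificate is then described at critical parameter values, and is corrected to an exact one.

### A. Unique optimality conditions

Set $\Omega:=\mathrm{supp}(S)$, $M:=\sqrt T\,R'UV'$ and $\mathcal K:=\ker R$. Call $(S,M,\mathcal K)$ the *configuration*. The pair $(M,\mathcal K)$ is independent of $S$, and its law is the unique one that is invariant under rotations of $\mathbb R^F$ and $\mathbb R^T$.

Let $P_0$ and $Q_0$ project onto the column and row spaces of $M$. Put $P_1:=I-P_0-P_{\mathcal K}$ and $Q_1:=I-Q_0$, and define
$$\mathcal B:=\{B:\ B=0\text{ on }\Omega,\ \|B\|_\infty\le1\},\qquad \mathcal W:=\{W:\ W=P_1WQ_1,\ \|W\|\le\sqrt T\},$$
$$\mathcal F:=\mathcal B+\theta\mathcal W,\qquad J:=S-\theta M .$$
The next lemma is a form of the usual certificate conditions; cf. [16, Lemma 2].

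**Lemma 1.** *The pair $\{X_0,A_0\}$ solves (P1) if and only if $J\in\mathcal F$, that is, if and only if $S+\mathcal B$ meets $\theta(M+\mathcal W)$. It is the unique solution if $\mathcal F$ has nonempty interior and $\|J\|_{\mathcal F}<1$.*

*Proof.* Feasible points have the form $\{X_0+RH,A_0-H\}$. The directional derivative of the cost along $H$, divided by $\lambda$, is
$$\theta\langle M,H\rangle+\theta\sqrt T\|P_1HQ_1\|_*-\langle S,H\rangle+\sum_{e\notin\Omega}|H_e|=\|H\|_{\mathcal F}^*-\langle J,H\rangle .$$
This is nonnegative for all $H$ exactly when $J\in\mathcal F$. Under the stronger hypothesis it is positive for all $H\ne0$. ∎

### B. Approximate dual certificates

Call the parameters *critical* if there are $\tau_1,\tau_2\in(0,\infty)$ such that, with
$$h_j(x):=\min\{\tau_jx,c_j\},\qquad a:=\int xh_1\,d\mu_1,\qquad b:=\int xh_2\,d\mu_2,$$
one has
$$m_1+\int h_1^2d\mu_1=m_2+\int h_2^2d\mu_2=a^2+b^2=:q,\qquad \frac a{\tau_1}+\frac b{\tau_2}=1. \tag{5}$$
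The last equation is equivalent to $(\tau_1-a)(\tau_2-b)=ab$. Also let $\delta_j(\kappa):=\max_qw_j^2(q)/q$, which does not depend on $\theta$. The following scalar facts are proved in Appendix A.

**Lemma 2.**

1. *$\Delta$ and $\delta_j$ are continuous in all parameters. For fixed $\theta,\kappa,l,f$, both $\Delta$ and $\delta_1+\delta_2-1$ are positive when $p$ and $\rho$ are small enough.*
2. *If $\Delta(\theta,\kappa)=0$, then the parameters are critical.*
3. *If $\delta_1(\kappa)+\delta_2(\kappa)=1$, then for some $\theta$ the parameters are critical with $\tau_2b=q$.*
4. *One has $\delta_1(1)=1-\psi_1$ and $\delta_2(1)=(l-\psi_*)/f$. If their sum exceeds one, then $\Delta(\theta_*,1)>0$.*

Residuals will be measured with the body
$$\mathcal C:=\{B+W:\ \|B\|_\infty\le1,\ \|W\|\le\sqrt T\},$$
which places no restriction on supports or singular vectors.

**Proposition 1.** *At critical parameters the following hold.*

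- (a) *$\mathbb E\min_{X\in\kappa\mathcal F}\|J-X\|_{\mathcal C}\to0$.*
- (b) *If $\kappa>1$, then w.h.p. $S+\mathcal B$ does not meet $\theta(M+\mathcal W)$. If also $\tau_2b=q$, then w.h.p. it meets no positive multiple of $M+\mathcal W$.*

The proof occupies Section V.

### C. Exact dual certificate construction

Part (a) alone does not give a certificate, because the residual need not respect the constraints that define $\mathcal F$. To absorb it, one starts from a slightly harder problem and releases some of its constraints at random.

**Proposition 2.** *Let $\gamma>0$. Suppose that (a) holds with some $\kappa<1$ for the parameters $(p+\gamma,\rho+2\gamma,l-\gamma,f)$, along every sequence of dimensions with these limits. Then for the parameters $(p,\rho,l,f)$ and the same $\theta$, w.h.p. $\mathcal F$ has nonempty interior and $\|J\|_{\mathcal F}<1$.*

*Proof.* Let $K:=\lceil3\log\log T\rceil$, $n_k:=\lfloor\gamma2^{-k}T\rfloor$ and $n:=\sum_{k=1}^Kn_k$. Put $p_k:=p+\gamma2^{-k}$ for $0\le k<K$, and $p_K:=p$.

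Draw a configuration $(S^+,M^+,\mathcal K_0)$ with $p,r,L$ replaced by $p_0,\ r+2n,\ L-n$. Let $\Omega_0$ be the support of $S^+$, let $\mathcal V_0$ be the row space of $M^+$, and set $J^+:=S^+-\theta M^+$. In round $k=1,\dots,K$, make these independent choices:

- Obtain $\Omega_k$ by deleting each element of $\Omega_{k-1}$ with probability $1-p_k/p_{k-1}$.
- Draw two uniform $n_k$-dimensional subspaces $\mathcal A_1,\mathcal A_2$ of $\mathcal V_{k-1}$. Let $\mathcal V_k$ be the orthogonal complement of $\mathcal A_1+\mathcal A_2$ in $\mathcal V_{k-1}$.
- Draw a uniform $n_k$-dimensional subspace $\mathcal A_3$ of $\mathcal K_{k-1}$. Let $\mathcal K_k$ be its orthogonal complement in $\mathcal K_{k-1}$.

Let $\mathcal F_k$ be the body associated with $(S^+\circ1_{\Omega_k},\,M^+P_{\mathcal V_k},\,\mathcal K_k)$. These bodies increase with $k$. The last configuration has the law prescribed by $(p,r,L)$; call it $(S,M,\mathcal K)$.

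Fix $\epsilon_0\in(0,1/2)$ and set $\epsilon_k:=\epsilon_{k-1}^{3/2}$. Let $\|\cdot\|_{(k)}$ be the norm with unit ball $\mathcal F_k+\epsilon_k\mathcal C$. Let $g_k:=\mathbb E_G\|G\|_{(k)}$, where only an independent Gaussian matrix $G$ is averaged. Constants below depend on neither $k$ nor $\epsilon_0$.

*Step 1: one round.* Condition on everything before round $k$, and write $\mathbb E_k$ for the conditional expectation. With $P_1,Q_1$ taken from configuration $k-1$, set
$$\hat P:=P_1+\frac{\dim\mathcal V_{k-1}}{n_k}P_{M^+\mathcal A_1}+\frac{\dim\mathcal K_{k-1}}{n_k}P_{\mathcal A_3},\qquad \hat Q:=Q_1+\frac{\dim\mathcal V_{k-1}}{n_k}P_{\mathcal A_2}.$$
Let the matrix $\hat D$ equal one off $\Omega_{k-1}$, equal $(1-p_k/p_{k-1})^{-1}$ on the deleted entries, and vanish on $\Omega_k$. Then $\hat P,\hat Q,\hat D$ are independent, and their means are $I$, $I$ and the all-ones matrix. Moreover, $\|\hat P\|$, $\|\hat Q\|$ and $\|\hat D\|_\infty$ are at most $C2^k$.

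For a fixed $X=B+W\in\mathcal C$, put $\hat X:=\hat D\circ B+\hat PW\hat Q$. By construction,
$$\hat X\in C4^k\mathcal F_k,\qquad \mathbb E_k\hat X=X .$$
The matrix $\hat D\circ B$ has independent entries bounded by $C2^k$. The matrix $\hat PW\hat Q$ is a $C4^k\sqrt T$-Lipschitz function, in Frobenius norm, of three Haar rotations of dimension at least $n_k$. By T1), $X-\hat X$ is sub-Gaussian with constant $C8^k$. Hence T2) gives
$$\mathbb E_k\|X-\hat X\|_{(k-1)}\le C8^kg_{k-1}.$$
Since $\|\cdot\|_{(k)}\le\epsilon_{k-1}^{-1/2}\|\cdot\|_{(k-1)}$, it follows that
$$\mathbb E_k\|X\|_{(k)}\le C8^k\epsilon_{k-1}^{-1/2}(1+g_{k-1}).$$

Any $Z$ with $\|Z\|_{(k-1)}=1$ is an element of $\mathcal F_{k-1}\subset\mathcal F_k$ plus $\epsilon_{k-1}X$, for some $X\in\mathcal C$. By homogeneity, every $Z$ determined before round $k$ satisfies
$$\mathbb E_k\big(\|Z\|_{(k)}-\|Z\|_{(k-1)}\big)_+\le C8^k\epsilon_{k-1}^{1/2}(1+g_{k-1})\,\|Z\|_{(k-1)}. \tag{6}$$
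Averaging over $Z=G$ gives the same inequality with $g_k,g_{k-1}$ in place of the norms of $Z$.

*Step 2: initialization.* By (a), $\|J^+\|_{(0)}\le\kappa$ w.h.p., and $\mathbb E\|J^+\|_{(0)}\le\kappa+o(1)$. The symmetry $M^+\mapsto-M^+$ then gives $\mathbb E\|S^+\|_{(0)}\le\kappa+o(1)$.

Filling the zeros of $S^+$ with independent signs adds an element of $\mathcal F_0$. It produces a matrix of i.i.d. signs independent of $\mathcal F_0$, whose mean norm is thus at most $3$ for large $T$.

Split $G$ into its entries of magnitude at most $x:=C\sqrt{\log(1/\epsilon_0)}$ and the rest. By the contraction principle, the first part has mean norm at most $3x$. By T4), the second has mean operator norm at most $\epsilon_0\sqrt T$. Therefore
$$\mathbb Eg_0\le C\sqrt{\log(1/\epsilon_0)} .$$

*Step 3: all rounds.* Stop the sequences $g_k$ and $\|J^+\|_{(k)}$ as soon as either exceeds $\epsilon_0^{-1/8}$. By (6), their total upward movement up to and including that time has mean at most
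$$C\epsilon_0^{-1/4}\sum_{k\ge1}8^k\epsilon_{k-1}^{1/2}\le C\epsilon_0^{1/4}.$$
Combine this with Step 2 and Markov's inequality. With probability at least $1-C\epsilon_0^{1/10}-o(1)$, one has $\|J^+\|_{(0)}\le\kappa$ and $g_0\le\epsilon_0^{-1/8}/2$, and the total upward movement is at most $(1-\kappa)/2$. On this event no stopping occurs, and
$$g_K\le\epsilon_0^{-1/8},\qquad\|J^+\|_{(K)}\le(1+\kappa)/2 .$$

*Step 4: removal of the residual.* Projecting $G$ on the direction of $X$ and using Jensen's inequality shows that $\|X\|_{(K)}\le2g_K\|X\|_F$. Elements of $\mathcal C$ have Frobenius norm at most $CT$. Hence, for all $H$,
$$\|H\|_{\mathcal C}^*\le CTg_K\big(\|H\|^*_{\mathcal F_K}+\epsilon_K\|H\|_{\mathcal C}^*\big).$$
The choice of $K$ gives $T\epsilon_K\to0$. Thus $\mathcal C\subset2CTg_K\mathcal F_K$ for large $T$. In particular, $\mathcal F_K$ has nonempty interior and $\epsilon_K\mathcal C\subset o(1)\mathcal F_K$, so $\|J^+\|_{\mathcal F_K}<1$. Neither conclusion involves $\epsilon_0$. Letting $\epsilon_0\to0$ shows that they hold w.h.p.

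Finally, reversing the signs of $S^+-S$ and $M^+-M$ preserves their joint law with $(S,M,\mathcal K)$. It changes $J^+$ into $2J-J^+$. So w.h.p. both matrices have $\mathcal F_K$-norm less than one, and the same holds for their average $J$. ∎

### D. Completing the proof

*Parts I) and III).* Let $\Delta(\theta,1)>0$. For small $\gamma$, this remains true at $(p+\gamma,\rho+2\gamma,l-\gamma,f)$. At those parameters, $\Delta(\theta,\kappa)\to-\max\{m_1,m_2\}<0$ as $\kappa\to0$. Hence $\Delta(\theta,\kappa)=0$ for some $\kappa\in(0,1)$. Lemma 2, Propositions 1(a) and 2, and Lemma 1 give I). Part III) follows from item 4 of Lemma 2.

*Parts II) and IV).* Deleting nonzero entries of $A_0$ and singular triples of $X_0$ enlarges $S+\mathcal B$ and $M+\mathcal W$. It therefore suffices to prove failure with $(p,\rho)$ replaced by $(sp,s\rho)$, for some $s\in(0,1)$.

Under II), choose $\kappa>1$ with $\Delta(\theta,\kappa)<0$. By item 1 of Lemma 2, some $s$ makes $\Delta(\theta,\kappa)=0$. Item 2, Proposition 1(b) and Lemma 1 give failure.

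Under IV), choose $\kappa>1$ with $\delta_1(\kappa)+\delta_2(\kappa)<1$, and then choose $s$ so that this sum equals one. Item 3 and the second claim of Proposition 1(b) exclude all $\lambda>0$ at once. For $\lambda=0$, the optimal $X$ is zero because $R$ is onto. ∎

## V. Decoupling of Entrywise and Spectral Maps

This section proves Proposition 1. Projection onto $S+\kappa\mathcal B$ acts on entries, while projection onto $\theta(M+\kappa\mathcal W)$ acts on singular values. It will be shown that, after a linear term is subtracted, the output of either kind of map looks Gaussian to the other kind.

### A. Three orthogonal spaces

Realize $P_0,P_1,Q_0,Q_1$ as fixed projectors conjugated by Haar elements of $SO(F)$ and $SO(T)$. Let $G^0,G^1,\dots$ be independent Gaussian matrices, independent of these rotations. For an odd function $h$ and a matrix with singular value decomposition $X=\sum_i\sigma_iu_iv_i'$, write
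$$h[X]:=\sqrt T\sum_ih(\sigma_i/\sqrt T)\,u_iv_i' .$$
Two kinds of maps are allowed.

- An *entrywise map* applies a fixed odd smooth function $\mathbb R^m\to\mathbb R$, with bounded first and second derivatives, to the corresponding entries of $m$ matrices.
- A *spectral map* is $X\mapsto h[PXQ]$, where $P\in\{I,P_0,P_1\}$ and $Q\in\{I,Q_0,Q_1\}$. Here $h$ is a fixed odd smooth function, and $h''$ has compact support.

For a random $N\times N$ matrix, put $\overline{\mathrm{tr}}:=N^{-1}\mathbb E\,\mathrm{tr}$. The *centered output* of a map $\phi$ at inputs $X_1,\dots,X_m$ is
$$\phi(X_1,\dots,X_m)-\sum_j\overline{\mathrm{tr}}(\partial_j\phi)\,X_j,$$
where $\partial_j\phi$ is the Jacobian in the $j$-th argument, evaluated at these inputs.

Let $\mathcal G$ be the span of the $G^i$. Let $\mathcal E$ and $\mathcal S$ be the smallest linear spaces with these two properties:

- $\mathcal E$ contains the centered outputs of entrywise maps at inputs in $\mathcal G+\mathcal S$.
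- $\mathcal S$ contains the centered outputs of spectral maps at inputs in $\mathcal G+\mathcal E$.

Elements are sequences indexed by $T$. Each is built by a fixed finite list of operations, with deterministic coefficients that stay bounded as $T$ grows. Define
$$\langle X_1,X_2\rangle_\circ:=N^{-1}\mathbb E\langle X_1,X_2\rangle,\qquad|X|_\circ^2:=\langle X,X\rangle_\circ .$$

Write $\xi\prec T^\alpha$ if $\|\xi\|_{L^k}\le C_{k,\epsilon}T^{\alpha+\epsilon}$ for all $k$ and all $\epsilon>0$. Such bounds can be multiplied, and they survive maxima over polynomially many variables. A dot denotes the derivative along a unit tangent vector of the space in T1). Bounds on dotted quantities refer to the supremum over such vectors. The key lemma is proved in Appendix B.

**Lemma 3.**

1. *Every $X\in\mathcal G+\mathcal E+\mathcal S$ is an odd function of the Gaussian matrices. Its law is invariant under row and column permutations, its entries are uniformly sub-Gaussian, and $\|\dot X\|_F\prec1$.*
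2. *If $X_1$ and $X_2$ belong to two different spaces among $\mathcal G,\mathcal E,\mathcal S$, then $\langle X_1,X_2\rangle_\circ=O(T^{-1/3})$. The bound is uniform over bounded choices of the coefficients.*

Orthogonality already implies Gaussian behavior.

**Lemma 4.** *Suppose that $\nabla\Phi$ is an entrywise map and $X\in\mathcal G+\mathcal S$, or that $\nabla\Phi$ is a spectral map and $X\in\mathcal G+\mathcal E$. For an independent Gaussian matrix $G$,*
$$N^{-1}\mathbb E\Phi(X)=N^{-1}\mathbb E\Phi(|X|_\circ G)+O(T^{-1/3}).$$

*Proof.* Take for $G$ one of the $G^i$ not used by $X$, and set $X_s:=X\cos s+|X|_\circ G\sin s$. Then $\langle X_s,\partial_sX_s\rangle_\circ=0$. The gradient $\nabla\Phi(X_s)$ is a deterministic multiple of $X_s$ plus a centered output. By Lemma 3,
$$\partial_s\,N^{-1}\mathbb E\Phi(X_s)=\langle\nabla\Phi(X_s),\partial_sX_s\rangle_\circ=O(T^{-1/3}).$$
Integrate over $s\in[0,\pi/2]$. ∎

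Two choices of $\Phi$ will be used. First, take $\Phi(X)=\sum_e\cos X_e$ and apply the Cramér–Wold device. The entries at a fixed position of finitely many elements of $\mathcal G+\mathcal S$ are then asymptotically jointly Gaussian. Second, let $\varphi$ be even and smooth, with $\varphi(0)=0$ and $\varphi'''$ compactly supported. Then
$$\Phi(X)=T\sum_i\varphi\big(\sigma_i(PXQ)/\sqrt T\big) \tag{7}$$
has gradient $\varphi'[PXQ]$. So elements of $\mathcal G+\mathcal E$ have the singular value statistics of Gaussian matrices.

This does not exclude a few large singular values. The next lemma, proved in Appendix C, shows that they are harmless.

**Lemma 5.** *Let $\zeta>0$. If $E\in\mathcal G+\mathcal E$ and $|E|_\circ\le\zeta$ for large $T$, then*
$$\limsup_T\mathbb E\|E\|_{\mathcal C}\le4(2+\sqrt f)\zeta .$$

### B. An iteration at critical parameters

Assume (5), and extend $h_1,h_2$ to odd functions. Choose $x_p$ with $\Pr(|g|>x_p)=p$. The configuration can be realized as
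$$S=\mathrm{sgn}(G^1)\circ1_{\{|G^1|>x_p\}},\qquad M=\mathrm{sgn}[P_0G^2Q_0].$$

For small $\eta>0$, introduce the following smooth substitutes.

- Obtain $\tilde S$ by smoothing the jumps of the odd function defining $S$, monotonically and within $x_p<|x|<x_p+\eta$.
- Obtain $\tilde M$ by smoothing $\mathrm{sgn}$ in the same way within $|x|<\eta$.
- Let $\chi$ be even and smooth with values in $[0,1]$. It equals one for $|x|\le x_p-\eta$ and zero for $|x|\ge x_p$.
- Let $\tilde h_j$ be an odd mollification of $h_j$ at scale $\eta$, so that $|\tilde h_j|\le c_j$.

Starting from $Z_0:=G^0$, define for $t\ge0$
$$\Gamma_t:=\tilde S+\chi(G^1)\circ\tilde h_1(Z_t),\qquad E_t:=(\Gamma_t-a_tZ_t)/b,$$
$$\Lambda_t:=\theta\tilde M+\tilde h_2[P_1E_tQ_1],\qquad Z_{t+1}:=(\Lambda_t-b_tE_t)/a .$$
Here $a_t:=\overline{\mathrm{tr}}(\partial\Gamma_t/\partial Z_t)$ and $b_t:=\overline{\mathrm{tr}}(\partial\Lambda_t/\partial E_t)$. By construction,
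$$\Gamma_t\in\tilde S+\kappa\mathcal B,\qquad\Lambda_t\in\theta(\tilde M+\kappa\mathcal W). \tag{8}$$
Also, $Z_t\in\mathcal S+\mathrm{span}(G^0,G^2)$ and $E_t\in\mathcal E+\mathrm{span}(G^1)$. By Lemma 3, each of $\tilde M,Z_0,Z_1,\dots$ is asymptotically orthogonal to each of $G^1,E_0,E_1,\dots$.

Below, $\varepsilon$ denotes any quantity with $\lim_{\eta\to0}\limsup_T|\varepsilon|=0$ for fixed $t$. The sign $\approx$ means equality up to $\varepsilon$, measured in $|\cdot|_\circ$ for matrices. Clearly $\tilde S\approx S$, and the Marchenko–Pastur law gives $\tilde M\approx M$.

*The norms are stationary.* Suppose $|Z_t|_\circ\approx1$. By Lemma 4, corresponding entries of $Z_t$ and $G^1$ are asymptotically independent normal variables. Thus
$$|\Gamma_t|_\circ^2\approx q,\qquad\langle\Gamma_t,Z_t\rangle_\circ\approx a .$$
Orthogonality of $Z_t$ and $E_t$ yields $a_t\approx a$ and $|E_t|_\circ^2\approx(q-a^2)/b^2=1$.

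Next apply (7) with $\varphi=\tilde h_2^2$ and $\varphi=x\tilde h_2$. The two summands of $\Lambda_t$ are orthogonal, and $\langle\tilde M,E_t\rangle_\circ\approx0$. Therefore
$$|\Lambda_t|_\circ^2\approx q,\qquad\langle\Lambda_t,E_t\rangle_\circ\approx b .$$
Hence $b_t\approx b$ and $|Z_{t+1}|_\circ\approx1$. By induction, for every fixed $t$,
$$|Z_t|_\circ\approx|E_t|_\circ\approx1,\qquad\Gamma_t\approx aZ_t+bE_t,\qquad\Lambda_t\approx aZ_{t+1}+bE_t. \tag{9}$$

*The iterates converge.* Put $d_t:=|Z_{t+1}-Z_t|_\circ^2$ and $e_t:=|E_{t+1}-E_t|_\circ^2$. For jointly Gaussian standard normal variables $z_1,z_2$ with $\mathbb E(z_1-z_2)^2=d$, let $y:=h_1(z_1)-h_1(z_2)$ and
$$\beta(d):=(1-p)\,\mathbb E\big[y\,(\tau_1(z_1-z_2)-y)\big].$$
The integrand is nonnegative, and it is positive when $z_2<\kappa/\tau_1<z_1$. So $\beta$ is continuous on $[0,4]$ and positive on $(0,4]$. Set $\beta(d):=\beta(4)$ for $d>4$.

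Evaluate
$$\tau_1\langle\Gamma_{t+1}-\Gamma_t,Z_{t+1}-Z_t\rangle_\circ-|\Gamma_{t+1}-\Gamma_t|_\circ^2$$
in two ways, by (9) and by Lemma 4. This gives
$$a(\tau_1-a)d_t-b^2e_t\approx\beta(d_t). \tag{10}$$

The matrix $h_2[P_1EQ_1]$ is the projection of $\tau_2E$ onto the convex set $\theta\kappa\mathcal W$. Projections are firmly nonexpansive, so
$$|\Lambda_{t+1}-\Lambda_t|_\circ^2\le\tau_2\langle\Lambda_{t+1}-\Lambda_t,E_{t+1}-E_t\rangle_\circ+\varepsilon .$$
By (9), this reads $a^2d_{t+1}\le b(\tau_2-b)e_t+\varepsilon$. Together with (10) and $(\tau_1-a)(\tau_2-b)=ab$, one obtains
$$d_{t+1}\le d_t-\frac{\tau_2-b}{a^2b}\,\beta(d_t)+\varepsilon .$$
Thus $d_t$ drops by a fixed amount whenever it exceeds a given positive level, and it never rises by more than $\varepsilon$. For every $\zeta>0$ there is then a $t$, independent of $\eta$ and $T$, such that
$$d_t\le\zeta^2+\varepsilon,\qquad e_t\le C\zeta^2+\varepsilon. \tag{11}$$

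### C. Proof of Proposition 1

Fix $\zeta$ and $t$ as in (11). Constants $C$ in this subsection do not depend on $\zeta$, $t$ or $\eta$.

*Part (a).* With $c:=a_{t+1}/a\approx1$, the definitions give
$$E:=\Gamma_{t+1}-c\Lambda_t=bE_{t+1}-cb_tE_t\in\mathcal G+\mathcal E .$$
By (11), $|E|_\circ\le C\zeta+\varepsilon$. Lemma 5 and $\|\Lambda_t\|\le C\sqrt T$ yield
$$\mathbb E\|\Gamma_{t+1}-\Lambda_t\|_{\mathcal C}\le C\zeta+\varepsilon .$$
By (8), the same bound holds for the mean $\mathcal C$-distance from $\tilde S-\theta\tilde M$ to $\kappa\mathcal F$.

Now condition on the configuration. The conditional mean of $\tilde S$ is $\alpha_1S$, with $\alpha_1\approx1$. The conditional mean of $\tilde M$ is $\alpha_2M$, with $\alpha_2\approx1$. Indeed, the polar factor of a square Gaussian matrix is independent of its positive factor, whose law is invariant under orthogonal conjugation.

By Jensen's inequality, the distance bound passes to $\alpha_1S-\alpha_2\theta M$. This matrix differs from $J$ by $\varepsilon$ in $\mathcal C$-norm, because $S,M\in\mathcal C$. Letting $T\to\infty$, then $\eta\to0$, and then $\zeta\to0$ proves (a).

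*Part (b).* Let $\Gamma$ be the projection of $\tau_1Z_t$ onto $S+\kappa\mathcal B$. Let $\Lambda$ be the projection of $\tau_2E_t$ onto $\theta(M+\kappa\mathcal W)$. Then $\Gamma\approx\Gamma_t$ and $\Lambda\approx\Lambda_t$. Define the outer normals
$$H_1:=\tau_1Z_t-\Gamma,\qquad H_2:=\tau_2E_t-\Lambda,$$
and set $\omega:=(\tau_1-a)/a=b/(\tau_2-b)>0$. From (9) and (11),
$$|\Gamma-\Lambda|_\circ+|H_1+\omega H_2|_\circ\le C\zeta+\varepsilon. \tag{12}$$

Suppose that $X$ lies in both $S+\mathcal B$ and $s\theta(M+\mathcal W)$, for some $s>0$. Then $\|X\|_F\le\sqrt N$. Since $\|X\|_F\ge s\theta\|M\|_F$, also $s\le C$. One has
$$\langle H_1,\Gamma-X\rangle\ge(\kappa-1)\sum_{e\notin\Omega}\big(\tau_1|(Z_t)_e|-\kappa\big)_+=:\Xi,\qquad\langle H_2,s\Lambda-X\rangle\ge0 .$$
Adding $\omega$ times the second inequality to the first gives
$$\Xi\le\|H_1\|_F\|\Gamma-\Lambda\|_F+C\sqrt N\,\|H_1+\omega H_2\|_F+\omega|s-1|\,|\langle H_2,\Lambda\rangle|. \tag{13}$$

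The left side is at least
$$(\kappa-1)\sum_e\chi(G^1_e)\min\{1,(\tau_1|(Z_t)_e|-\kappa)_+\}.$$
By Lemma 4, this sum has mean at least $2c_0N$ for small $\eta$ and large $T$, where $c_0>0$ depends only on $p,\kappa,\tau_1$. By T1) and Lemma 3, its fluctuations are $\prec T$. So $\Xi\ge c_0N$ w.h.p.

By (12), the first two terms on the right of (13) have mean at most $(C\zeta+\varepsilon)N$. The last term vanishes for $s=1$. Markov's inequality and $\zeta\to0$ prove the first claim.

For general $s$, T1) shows that $\|Z_{t+1}\|_F^2/N$, $\|E_t\|_F^2/N$ and $\langle Z_{t+1},E_t\rangle/N$ concentrate about their means. Then (9) gives
$$\mathbb E\big|N^{-1}\langle H_2,\Lambda\rangle-(\tau_2b-q)\big|=\varepsilon .$$
If $\tau_2b=q$, the last term of (13) is therefore negligible uniformly over $s\le C$. This proves the second claim. ∎

## VI. Closing Comments

For random singular vectors, signs and compression, the boundary between success and failure of (P1) has been determined in the proportional regime. With the best tuning, it agrees with the formula of [2] for a fully rotated problem. Two facts account for the agreement. Centered entrywise and spectral maps have asymptotically orthogonal outputs, and approximate certificates can be made exact at no cost in the threshold.

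The theorem does not describe the behavior on the boundary, or the width of the transition at finite size. The proof uses the rotational invariance of the ensembles and the symmetry of the signs. It does not cover structured routing matrices, nonnegative anomalies, or dense noise, and the corresponding thresholds are left open.

## Appendix

### A. Proof of Lemma 2

*Item 1.* One can write
$$\Delta=\sup_{0\le h_j\le c_j}\Big\{\sum_j\Big(\int xh_j\,d\mu_j\Big)^2-\max_j\Big(m_j+\int h_j^2d\mu_j\Big)\Big\},$$
$$\delta_j=\sup_{0\le h\le c_j}\frac{(\int xh\,d\mu_j)^2}{m_j+\int h^2d\mu_j}.$$
The measures $(1+x)\mu_j$ depend continuously on the parameters in total variation. Scaling each function by $c_j$ then shows continuity. Note that
$$\int x^2d\mu_1=1-p<1,\qquad\int x^2d\mu_2=(1-\rho)(l-\rho)/f<1. \tag{14}$$
Let first $p,\rho\to0$ and then $q\to0$. The choices $h=\min\{\tau x,c_j\}$ with small $\tau$ show that $w_1^2(q)/q\to1$ and $w_2^2(q)/q\to l/f$. This proves the positivity claims.

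*Item 2.* Let $q$ attain the value zero in (4). By Cauchy–Schwarz and (14), $w_j^2(q)<q$ for each $j$. So both $w_j(q)$ are positive, and $q>\max_jm_j$.

The functions $w_j$ are concave and nondecreasing. At $q$, the objective in (4) has nonnegative left derivative and nonpositive right derivative. Hence there are supergradients $\xi_j\ge0$ of $w_j$ at $q$ with
$$2w_1\xi_1+2w_2\xi_2=1 .$$
Each $\xi_j$ is a Lagrange multiplier for the quadratic constraint in (3). If $\xi_j>0$, that constraint is tight and the maximizer is $\min\{x/(2\xi_j),c_j\}$. In that case (14) gives $2w_j\xi_j<1$. Consequently both multipliers are positive, and $\tau_j:=1/(2\xi_j)$ satisfies (5).

*Items 3 and 4.* Using $w^2/q=\max_{s\ge0}(2sw-s^2q)$ and maximizing over $h$ pointwise,
$$\delta_j=\max_{s\ge0}\Big\{\int\big(x^2-(x-sc_j)_+^2\big)\,d\mu_j-s^2m_j\Big\}.$$
For $\kappa=1$, this and (14) give the stated values.

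The objective is strictly concave, with positive derivative at zero. Let $s_j>0$ be its maximizer, and take $\tau_j:=1/s_j$. Set $q_j:=m_j+\int h_j^2d\mu_j$. Optimality in $s$ for the fixed function $h_j$ gives
$$a=s_1q_1,\qquad b=s_2q_2,\qquad\delta_j=s_j^2q_j .$$
Since $s_2$ is proportional to $1/\theta$, exactly one $\theta$ makes $q_1=q_2=:q$. For this $\theta$,
$$a^2+b^2=q(\delta_1+\delta_2),\qquad a/\tau_1+b/\tau_2=\delta_1+\delta_2,\qquad\tau_2b=q .$$
Item 3 follows. For $\kappa=1$, one has $s_1=t_1$ and $s_2=t_*/\theta$, so this value of $\theta$ is $\theta_*$. Then $\Delta(\theta_*,1)\ge q(\delta_1+\delta_2-1)$, which proves item 4. ∎

### B. Proof of Lemma 3

*Regularity.* Let $h$ define a spectral map. Its derivative is a constant plus a smooth compactly supported function. So
$$h'(x)=c+\int\hat k(y)e^{iyx}dy$$
with $\hat k$ rapidly decaying. On symmetric matrices, the derivative of $A\mapsto h(A)$ is
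$$H\mapsto cH+\int\hat k(y)\int_0^1e^{isyA}He^{i(1-s)yA}\,ds\,dy .$$
For $A=T^{-1/2}\begin{pmatrix}0&X\\X'&0\end{pmatrix}$, the upper right block of $\sqrt T\,h(A)$ is $h[X]$. Therefore the Jacobian of $h[\cdot]$ satisfies
$$\|\partial h[X]\|\le C,\qquad\|\partial h[X_1]-\partial h[X_2]\|\le CT^{-1/2}\|X_1-X_2\|_F. \tag{15}$$

By induction on its construction, each element $X$ is an odd $C$-Lipschitz function of the Gaussian matrices when the rotations are fixed. For unit vectors $u,v$, the variable $u'Xv$ is thus centered and sub-Gaussian with constant $C$. A net argument gives $\|X\|\prec T^{1/2}$.

The projectors satisfy $\|\dot P\|_F,\|\dot Q\|_F\le CT^{-1/2}$. So the derivative of $PXQ$ has Frobenius norm at most $\|\dot X\|_F+CT^{-1/2}\|X\|$. A second induction gives $\|\dot X\|_F\prec1$.

All operations commute with row and column permutations applied jointly to the Gaussian matrices and the projectors. These permutations preserve the underlying law. This proves item 1.

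*Letters and words.* Let $G$ denote the collection of Gaussian matrices in use, and let $\tilde G$ be an independent copy. Fix $s\in[0,1]$ and put $G_s:=sG+\sqrt{1-s^2}\,\tilde G$. All bounds below are uniform in $s$.

A *letter* is a centered Jacobian $\partial_j\phi-\overline{\mathrm{tr}}(\partial_j\phi)I_N$. Its inputs may be computed from either $G$ or $G_s$, with the same rotations. Entrywise maps give diagonal letters, denoted $\mathsf D$. Spectral maps are gradients, so they give symmetric letters, denoted $\mathsf H$. All letters have bounded operator norm. Permutation symmetry, item 1 and (15) give
$$\mathbb E\,\mathsf D_{ee}=0,\qquad\overline{\mathrm{tr}}\,\mathsf H=0,\qquad\|\dot{\mathsf D}\|_F\prec1,\qquad\|\dot{\mathsf H}\|\prec T^{-1/2}. \tag{16}$$

A *word* is an alternating product $\mathsf H_1\mathsf D_1\mathsf H_2\cdots$ that begins with a spectral letter. The empty word is $I_N$. The following two statements will be proved together.

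- **W1)** Every nonempty word $\mathsf A$ satisfies $\|\mathsf A\|_\infty\prec T^{-1/2}$.
- **W2)** For any words $\mathsf A,\mathsf B$, every entry of $\mathsf A\mathsf B'$ differs from its mean by $\prec T^{-1/2}$.

Since $\mathbb E\,\mathsf D_{ee}=0$, statement W2) for a pair $\mathsf A,\mathsf B$ implies, for every diagonal letter $\mathsf D$,
$$\overline{\mathrm{tr}}(\mathsf D\mathsf A\mathsf B')=N^{-1}\sum_e\mathrm{Cov}\big(\mathsf D_{ee},(\mathsf A\mathsf B')_{ee}\big)\prec T^{-1/2}. \tag{17}$$

Assume W1) for words with at most $j$ spectral letters. This is vacuous for $j=0$. Let $\mathsf A,\mathsf B$ each contain at most $j$ diagonal letters, and differentiate an entry of $\mathsf A\mathsf B'$ by the product rule.

By (16), a derivative falling on a spectral letter contributes $\prec T^{-1/2}$. A derivative falling on a diagonal letter of $\mathsf A$ gives an entry of $\mathsf A_1\dot{\mathsf D}\mathsf A_2$. Here $\mathsf A_1$ is a nonempty word with at most $j$ spectral letters, and $\mathsf A_2$ is a product of letters. By Cauchy–Schwarz, this entry has magnitude at most
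$$\|\mathsf A_1\|_\infty\,\|\dot{\mathsf D}\|_F\,\|\mathsf A_2\|\prec T^{-1/2}.$$
Diagonal letters of $\mathsf B$ are handled by transposition. By T1), W2) and (17) hold for such pairs.

Now let $\mathsf A$ have $j+1$ spectral letters. A final diagonal letter changes entries by a bounded factor, so assume there is none. Then $\mathsf A$ has $j$ diagonal letters, and its entries concentrate by what was just proved. It remains to bound their means.

The matrix $\mathbb E\mathsf A$ has bounded operator norm and commutes with row and column permutations. Each off-diagonal entry is repeated at least $\min\{F,T\}-1$ times in its row, so it is $O(T^{-1/2})$. Each diagonal entry equals $\overline{\mathrm{tr}}\,\mathsf A$. This is zero when $j=0$. Otherwise, write $\mathsf A=\mathsf H_1\mathsf D_1\mathsf B$. Cyclicity of the trace and (17) give
$$\overline{\mathrm{tr}}\,\mathsf A=\overline{\mathrm{tr}}(\mathsf D_1\mathsf B\mathsf H_1')\prec T^{-1/2}.$$
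This proves W1) for $j+1$ spectral letters, and completes the induction.

*Orthogonality.* By the chain rule and induction, the Jacobian of an element with respect to any $G^i$ is a linear combination of terms of the following forms, with bounded deterministic coefficients:

- $I_N$, for an element of $\mathcal G$;
- nonempty words, for an element of $\mathcal S$;
- products $\mathsf D\mathsf B$, where $\mathsf B$ is a possibly empty word, for an element of $\mathcal E$.

Given the rotations, all elements have mean zero because they are odd. Apply T3) to each entry, sum over entries, and average over the rotations. This yields
$$\langle X_1,X_2\rangle_\circ=\sum_i\int_0^1\overline{\mathrm{tr}}\Big[\frac{\partial X_1}{\partial G^i}(G)\,\frac{\partial X_2}{\partial G^i}(G_s)'\Big]ds .$$
If $X_1\in\mathcal G+\mathcal S$ and $X_2\in\mathcal E$, every term has the form (17). If $X_1\in\mathcal S$ and $X_2\in\mathcal G$, every term is the normalized trace of a nonempty word, and W1) applies. All constants depend on the coefficients only through upper bounds on their magnitudes. This proves item 2. ∎

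### C. Proof of Lemma 5

Put $x_0:=(2+\sqrt f)\zeta$. Choose an even smooth $\varphi\ge0$ that vanishes on $[-x_0,x_0]$ and equals $x^2$ for $|x|\ge2x_0$. Use (7) with $P=I$ and $Q=I$.

A Gaussian matrix has operator norm at most $\sqrt F+\sqrt T$, up to a sub-Gaussian tail. Hence $\mathbb E\Phi(|E|_\circ G)$ is exponentially small, and Lemma 4 gives $\mathbb E\Phi(E)=O(T^{5/3})$.

Let $E^\sharp$ be obtained by soft-thresholding the singular values of $E$ at $2x_0\sqrt T$. Then $\|E^\sharp\|_F^2\le\Phi(E)$. By permutation symmetry, each row and column of $E^\sharp$ has mean squared norm $O(T^{2/3})$. These norms are 1-Lipschitz functions of $E$. By T1) and Lemma 3, they are all $\prec T^{1/3}$.

Let $\Pi_L$ and $\Pi_R$ project onto the left and right singular vectors of $E$ whose singular values are at least $3x_0\sqrt T$. For coordinate vectors $\mathbf e_i,\mathbf e_j$,
$$\|\Pi_L\mathbf e_i\|\le\frac{\|\mathbf e_i'E^\sharp\|}{x_0\sqrt T}\prec T^{-1/6},\qquad\|\Pi_R\mathbf e_j\|\prec T^{-1/6}. \tag{18}$$

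Choose an odd smooth $h$ that vanishes on $[-3x_0,3x_0]$, equals $x$ for $|x|\ge4x_0$, and satisfies $0\le h(x)\le x$ for $x\ge0$. Then
$$\|E-h[E]\|\le4x_0\sqrt T .$$

A small perturbation of $E$ of the form $(I-\Pi_L)H(I-\Pi_R)$ leaves $h[E]$ unchanged. So the Jacobian $\partial h[E]$ annihilates such matrices. It is also symmetric and bounded. By (18),
$$\big|\langle\mathbf e_i\mathbf e_j',\partial h[E](\dot E)\rangle\big|\le C\big(\|\Pi_L\mathbf e_i\|+\|\Pi_R\mathbf e_j\|\big)\|\dot E\|_F\prec T^{-1/6}.$$
The entries of $h[E]$ have mean zero by oddness. Thus T1) gives $\|h[E]\|_\infty\prec T^{-1/6}$. Writing $E=h[E]+(E-h[E])$ shows that $\mathbb E\|E\|_{\mathcal C}\le4x_0+o(1)$. ∎
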